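\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper, total={5.4in, 9.6in}]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{again}{Corollary~\ref{cor:theory}}
\newcommand{\eps}{\varepsilon}
\newcommand{\head}[1]{\bigskip\noindent{\em #1}\quad}

\begin{document}

\title{Conditional measure and finite intervals\\ in the random Turing degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Levin expressed the hope that many complications of the Turing degrees come from exotic
sequences, and that the theory of the remaining degrees is simpler. We show that no null set is
responsible for undecidability: if a set of degrees has measure one, then its partial order has an
undecidable $\forall\exists\forall$-theory. The reason is that finite lattices occur as intervals of
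random degrees. Every 2-random degree is the top of an interval of 2-random degrees that is
isomorphic to any given finite distributive lattice, and more generally to the dual of the congruence
lattice of any finite algebra. The proof extends the method by which Bauwens constructed computable
measures with non-computable conditional measures.
\end{abstract}

Jeff Paris showed that almost no sequence computes a minimal degree. The following version is known:

\begin{theorem}[Paris~\cite{Paris}; Barmpalias, Day and Lewis-Pye~\cite{BDL}]\label{th:paris}
No 2-random degree bounds a minimal degree.
\end{theorem}

\noindent
A sequence is 2-random if it is Martin-L\"of random relative to the halting problem, and a degree is
2-random if it contains such a sequence. The measure of a set of degrees is the uniform measure of the
set of their members.

The classical proof that the theory of the degrees is undecidable embeds finite lattices as initial
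segments~\cite{Lachlan}. By Theorem~\ref{th:paris}, a random sequence computes no such segment.
With minimal degrees as his example, Levin wrote in 1984~\cite[Section~5]{Levin}:
``One may hope that many complications of the Theory of Turing Degrees are caused by exotic examples
of this kind, and the theory of `realistic degrees' is simpler.'' He did not state a formal
conjecture. We consider the following version: {\em can one remove a null set of degrees, so that the
remaining partial order has a decidable theory?} The sets that Levin proposed to neglect are null, so
this version allows at least as much to be removed.

There is some evidence for a positive answer. Stillwell~\cite{Stillwell} showed that the theory is
decidable if all quantifiers are read as ``for almost all''. For ordinary quantifiers, the
undecidability proofs known to us rely on degrees that can be removed. The cone above $\mathbf 0'$
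consists of Martin-L\"of random degrees, but it is null. The coding of arithmetic by Greenberg and
Montalb\'an~\cite{GM} works below every 2-random degree, but it takes place below a 1-generic degree.
V'yugin found a rich structure in Levin's setting (see~\cite{HP}), but his results concern the Boolean
algebra of properties of degrees rather than the order.

\bigskip
One can try to replace initial segments by intervals with a random top. Already for the
two-element lattice this is a question of Barmpalias, Day and Lewis-Pye~\cite[Question~2]{BDL}, who
ask for the measure of the minimal covers. Kumabe~\cite{Kumabe} proved that 2-generic degrees are
minimal covers.

The difficulty lies in conditional measure. Let $(\beta,x)$ be random for a computable measure. If the
conditional measure given $\beta$ is computable from $\beta$, then $x$ is random for it relative to
$\beta$, by Takahashi's version of van Lambalgen's theorem (see~\cite{Bauwens}). In that case the
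interval between $\beta$ and $(\beta,x)$ is trivial or infinite. Bauwens~\cite{Bauwens} showed that
Takahashi's theorem fails without the computability assumption. Whenever an enumeration makes
progress, his measure ties another portion of the first coordinate to the later bits of the condition.
The measure of large rectangles does not change, and mass that the enumeration never reaches stays
where it was. The idea of hiding a halting computation at a small scale goes back to Ackerman, Freer
and Roy~\cite{AFR}. We use this method to prove our main result.

\begin{theorem}\label{th:main}
Let $L$ be the dual of the congruence lattice of a finite algebra.
\begin{itemize}
\item If $R$ is a set of degrees of measure one, then almost every degree is the top of an interval
that is isomorphic to $L$ and contained in $R$.
\item Every 2-random degree is the top of an interval that is isomorphic to $L$ and consists of
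2-random degrees.
\end{itemize}
\end{theorem}

\noindent
The intervals are taken in the structure of all Turing degrees. The theorem covers all finite
distributive lattices, since these are congruence lattices of finite lattices~\cite{GS} and their duals
are again distributive. It also covers the subspace lattices of finite vector spaces and the duals of
finite partition lattices. We do not treat finite lattices without such a representation; whether
there are any is the finite lattice representation problem of universal algebra. The theorem gives a
negative answer to our version of Levin's question:

\begin{corollary}\label{cor:theory}
If a set $R$ of degrees has measure one, then the $\forall\exists\forall$-theory of $(R,\le)$ is
undecidable.
\end{corollary}

\noindent
For example, this holds for the $n$-random degrees for each $n$. We prove the corollary at the end.

Besides the method of Bauwens, the proof borrows the tree of strategies and the $e$-states of
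priority arguments, and Kurtz's technique of risking a small amount of measure (see~\cite{DH}). The
use of maps that preserve a lattice of equivalence relations, and the comparison of one computation
with both halves of a splitting, come from the initial segment constructions of Lachlan, Thomason and
Lerman (see~\cite{Lerman}).

\head{Definitions}
Fix a finite algebra with universe $\Theta$ of size $q\ge 2$. Let $F$ be the set of maps
$\Theta\to\Theta$ that preserve all congruences. It contains the constants and all unary polynomials,
and is closed under composition. Hence, an equivalence relation is a congruence if and only if every
map in $F$ preserves it. For $x\in\Theta^{\mathbb N}$ and a congruence $\pi$, let $x/\pi$ be the
sequence of the $\pi$-classes of the terms of $x$. Let $\Phi_0,\Phi_1,\dots$ list the monotone machines
that read a bit sequence and a sequence over $\Theta$. Let $\theta=1/(2q^2)$ and fix a rational
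$\delta\in(0,\theta]$.

\medskip
We construct a computable measure $P$ on pairs $(\beta,x)$ such that, with probability at least
$1-\delta$, the interval between $\beta$ and $(\beta,x)$ consists exactly of the degrees of the pairs
$(\beta,x/\pi)$.

We first explain the idea. Given finitely many bits of $\beta$, a variable $x_j$ has some
{\em current} value with probability $1-\eps$, and otherwise it is uniform in $\Theta$. When a
computation halts, we use the next bits of $\beta$ to split this distribution into parts. The parts
average to the old distribution, so $P$ remains computable. If the computation never halts, the mass
$\eps$ stays where it is, and the total of such masses is at most~$\delta$. Usually a split just makes
$\eps$ smaller, but sometimes it changes the current value. The old value then remains possible, with
a probability that does not depend on how small $\eps$ was.

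This allows a priority construction in which the moves are made by chance. For each $e$ we sort the
variables according to which of their values $\Phi_e$ tells apart. We keep one sort, and $\beta$
discloses the others. From time to time we tie two variables together by a map in $F$. This forces
the sort that we keep to be a congruence.

\head{Blocks}
A random process runs in steps $t=1,2,\dots$ The sequence $\beta$ records its random choices in a
prefix-free code. Each step begins with a fair coin toss that is only recorded. At some steps the
process creates the next variable $x_j$.

The variables are grouped into {\em blocks}. A block has finitely many {\em positions}, each of which
assigns values to its variables. It has a {\em current position} and a {\em risk} $\eps\le\theta$. The
{\em distribution} of the block is $1-\eps$ times the point mass at the current position, plus $\eps$
times the distribution of the target of a {\em jump}. There are two kinds of blocks.
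\begin{itemize}
\item The positions of a {\em simple} block are the elements $c\in\Theta$. Each of its variables has
the value $f(c)$ for some fixed $f\in F$, and for one of them, the {\em leading} variable, $f$ is the
identity. The target of a jump is uniform in $\Theta$.
\item A {\em double} block consists of the variables of two simple blocks, and its positions are
pairs. It has parameters $a\in\Theta$ and $G\subseteq F$. For $g\in G$, the {\em cross} $X_g$ is the
union of the two {\em arms}
\[
\{(c,g(c)):c\in\Theta\}\qquad\text{and}\qquad\{(a,y):y\in\Theta\}.
\]
We identify each arm with $\Theta$. The arms meet in the {\em centre} $(a,g(a))$. The positions are the
points of these crosses. A jump selects $g\in G$, an arm of $X_g$ and a target on this arm, each
uniformly, and replaces $G$ by $\{g\}$.
\end{itemize}
After a jump, the target is the current position and the risk is $\theta$. Note that the new
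distribution, averaged over the jump, equals the distribution of the target. We use three operations.
\begin{itemize}
\item {\em Lowering} the risk from $\eps$ to $\eps'\le\eps/2$. The block jumps with probability
$(\eps-\eps')/(1-\eps')$, which lies between $\eps/2$ and $\eps$. Otherwise its risk becomes $\eps'$.
\item {\em Dissolving} a double block. This is lowering to $0$, with one change: if the block jumps
away from the centre of the selected cross, it becomes the simple block given by the selected arm.
(For the arm $\{a\}\times\Theta$, the variables of the first component are split off with risk $0$.)
\item {\em Joining} simple blocks $A$ and $B$. Independently, each block is marked with probability
equal to its risk. If at most one is marked, then a marked block jumps and an unmarked block gets
risk~$0$. If both are marked, they form a double block of risk $\theta$, and this also counts as a
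jump. Its parameter $a$ is the current position of $A$. Its current position $z=(b,y)$ is chosen with
probability $p(z)$, and $G=\{g\in F:g(b)=y\}$.
\end{itemize}
It remains to define $p$. Let $\nu_z$ be the distribution of the target of a jump for the last block,
and let $U$ be the uniform distribution on $\Theta^2$. The map
\[
p\;\longmapsto\;\frac{U-\theta\sum_z p(z)\nu_z}{1-\theta}
\]
sends probability vectors to probability vectors with all entries at least $\theta$, and contracts
$\ell_1$-distances. We take its fixed point, which is rational. With this choice the distribution of
the new double block averages to $U$. Hence, {\em each operation preserves on average the product of
the distributions of the blocks}.

A block is {\em dead} if its risk is $0$ or if it has been {\em abandoned}, and {\em live} otherwise.
A dead block keeps its current position and its distribution forever. Live blocks are ordered by the
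age of their variables.

\head{The process}
We use a tree. A node $u$ of length $2e$ is a {\em checker} for $\Phi_e$. It has a child $u\Gamma$ for
each graph $\Gamma$ on $\Theta$, and a rightmost child $u\bot$. The graphs are ordered so that
$\Gamma'$ is to the left of $\Gamma$ whenever $\Gamma'\supsetneq\Gamma$. A node of odd length is a
{\em mixer} and has one child. The nodes {\em below} $v$ are $v$ and its descendants.

A node {\em holds} at most one block, and is otherwise {\em empty}. When a node without a number is
visited, it receives the least number $n\ge1$ not used before, and the {\em allowance} $\delta2^{-n}$.
To {\em reset} $v$ means that all nodes below $v$ lose their numbers and abandon their blocks. To
{\em place} a block at $v$ means to lower its risk to the allowance of $v$; if it does not jump, $v$
then holds it.

At most one live block is not held. It is called {\em free} and it visits nodes. A block may have an
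{\em address}, which is a node $d$. The {\em stops} of $d$ are the checkers $u$ such that $d$ is below
$u\Gamma$ for some graph $\Gamma$, in order from the root, followed by $d$ itself.

If there is no free block at step $t$, a new {\em round} starts. We create a variable, which forms a
simple block with risk $\theta$, some fixed current position and no address, and we send it to the
root. Otherwise, let the free block $K$ be at $v$.
\begin{enumerate}
\item Let $v$ be a mixer. If $K$ is double, dissolve it. If $K$ is simple and $v$ holds $A$, join $A$
and $K$; this empties $v$. If $K$ is simple and $v$ is empty, toss a coin, and either place $K$ at $v$
or send it to the child of $v$.
\item If $v$ is an empty checker, place $K$ at $v$.
\item Let $v$ be a checker for $\Phi_e$ that has held $K'$ since step $s$. Run $\Phi_e$ for $t$ steps
on the existing bits of $\beta$ and the current values of the existing variables. If it outputs fewer
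than $s$ symbols, send $K$ to $v\bot$. Otherwise lower the risk of $K$ to $0$. If $K$ does not jump,
reset $v\bot$, free $K'$ and {\em examine} it.
\end{enumerate}
In an examination, the {\em output} of a position of $K'$ is the result of the same run of $\Phi_e$
with $K'$ put at this position, cut to at most $s$ symbols. The output of the current position has
length exactly $s$. Two positions on a cross are {\em $\Gamma$-close} if they lie on a common arm and
are not adjacent in $\Gamma$, or if each of them is in this relation with the centre. There are three
cases.
\begin{itemize}
\item If $K'$ is simple, $v$ {\em passes} it to the graph $\Gamma$ formed by the pairs of positions
with incomparable outputs.
\item If $K'$ is double and has address $v$, dissolve it.
\item Let $K'$ be double with an address below $v\Gamma$. If one of its crosses contains a position
that is $\Gamma$-close to the current one and has an output incomparable with it, there is an
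{\em alarm} at $\Gamma$. Then reset $v\Gamma$ and the children to its right, give $K'$ the address $v$,
and dissolve it. Otherwise $v$ passes $K'$ to $\Gamma$.
\end{itemize}
When $v$ passes a block to $\Gamma$, the children to the right of $v\Gamma$ are reset. If the address
of the block is below $v\Gamma$, it goes to its next stop. Otherwise it is sent to $v\Gamma$. A block
that is sent to a child loses its address.

Finally, a block that jumps at $v$ is free. It keeps its address if this is below $v$, and otherwise
it gets the address $v$. It then goes to its first stop. Thus, after a jump, a block returns through
all checkers that passed it.

Double blocks visit only their stops, so the cases above are exhaustive. A block that visits $v$ has
risk $\theta$ or the allowance of a proper ancestor of $v$. Such an ancestor has a smaller number, so
every placement at least halves the risk.

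\begin{lemma}\label{lem:order}
The process has the following properties.
\begin{enumerate}
\item[(a)] If the free block is at $v$, then no node to the right of $v$ holds a block, and a proper
ancestor $u$ of $v$ holds one if and only if $v$ is below $u\bot$. If the free block is double or its
address is strictly below $v$, then $v$ is empty.
\item[(b)] Suppose a block jumps below $u\Gamma$. Unless $u\Gamma$ is reset first, it is the next
block that $u$ examines, and until then no node below $u\Gamma$ is visited.
\item[(c)] If the free block is below $v$ at two steps and $v$ is not reset in between, then the
blocks held by nodes not below $v$ are the same at both steps, and they have not been touched.
\item[(d)] The free block is the youngest live block, and a join involves the two youngest.
\item[(e)] If $u$ passes a simple block to $\Gamma$, then positions adjacent in $\Gamma$ have
incomparable outputs in all later examinations by $u$. This remains true on each arm of a double block
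formed from two such blocks, and for the simple block obtained from such an arm.
\end{enumerate}
\end{lemma}

\begin{proof}
We use a joint induction on time. Note that the free block gets below $u\Gamma$ from outside only if
$u$ passes it to $\Gamma$.

(a) Sending a block to a child preserves the claim, because of the resets. After a jump at $v$, the
block goes to $v$ or to an ancestor, and the claim is inherited from $v$. Suppose $u$ passes a block to
$\Gamma$ and it goes to its next stop. By (b), the nodes below $u\Gamma$ are as the block left them. It
left from this stop or from a later one, and the claim held there.

(b) By (a), the block finds the stops up to $u$ empty. While one of them holds it, that checker passes
nothing else. The block can leave its route only by being abandoned, by an alarm, or by a pass to
another graph, which is larger by (e). Each of these resets $u\Gamma$.

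(c) By (a), at both steps these blocks are held to the left of $v$, or by ancestors $u$ with $v$ below
$u\bot$. A visit to the left of $v$ requires a pass that resets $v$. If such an ancestor frees its
block, $v$ is reset too. Any other reset of these nodes is done by an ancestor of $v$ and includes $v$.

(d) A block held by $v$ was the youngest when it was placed. By (a) and (c), at a later visit to $v$
every younger live block is free or held below $v\bot$. In rule~3 these blocks die before the held
block is freed.

(e) By (d), older blocks do not move in the meantime. So the later runs of $\Phi_e$ have more time,
a larger $s$, and inputs that extend the earlier ones. For the arm $\{a\}\times\Theta$, note that the
first block was at $a$ when the second one was passed.
\end{proof}

Each number accounts for at most one held or abandoned block. Hence, the total risk of these blocks is
at most $\delta$. Without a jump, the free block only travels down the tree, and the round ends after
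operating on each live block at most once. So at every step, the round has probability at least
$1-\theta-\delta>1/2$ to end without another jump. Almost surely there are infinitely many rounds.

We can now define $P$. The sequence $\beta$ is generated by the process. Given its first $t$ steps, the
existing variables are distributed according to the product of the distributions of all blocks. These
requirements are consistent, because the operations preserve this product on average. To compute $P$ on
a rectangle, run all histories until those that have not yet created enough bits and variables have
small total probability. Because of the coin tosses, the distribution of $\beta$ has no atoms.

\head{The true path}
We often use the following principle, see Lemma~\ref{lem:levy} in the appendix. Suppose that on
infinitely many occasions we {\em prescribe} outcomes for some future random choices. Suppose also that
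each time, the conditional probability that no prescription is violated exceeds a fixed positive
constant. Then almost surely infinitely many occasions are successful.

At a node that is no longer reset, all outcomes of the operations have probabilities bounded away from
zero. The same holds for the event that a block does not jump on its way back to this node. So we may
prescribe any bounded number of such events. We apply the principle countably many times, and from now
on we assume that all these applications work for $\beta$.

\begin{lemma}\label{lem:path}
There is an infinite branch, the {\em true path}, whose nodes are visited infinitely often and reset
finitely often. Each mixer on it is infinitely often visited by a simple block while it is empty. If it
contains $u\bot$, then $u$ eventually holds one block forever and sends almost all visitors to $u\bot$.
\end{lemma}

\begin{proof}
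The root is visited in every round. Let $v$ be visited infinitely often, and consider the steps after
its last reset.

Let $v$ be a mixer. A double block visits $v$ only if the preceding operation at $v$ was a jump. If
there are infinitely many joins or dissolutions at $v$, then infinitely many have no jump, and the next
visitor is simple and finds $v$ empty. If there are finitely many, almost all visits are of this kind.
The coin sends infinitely many of these blocks to the child.

Let $v$ be a checker. It does not remain empty forever. Suppose it holds one block forever. Then
rule~3 lowers only finitely many risks, since otherwise one of these operations would have no jump. So
almost all visitors go to $v\bot$.

Otherwise, $v$ makes infinitely many examinations. A double block gets the address $v$ only by an
alarm, and it survives only finitely many dissolutions. So there is a leftmost graph $\Gamma$ with
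infinitely many passes or alarms.

We show that there are finitely many alarms at $\Gamma$. Consider an alarm caused by the current
position $h$ and a position $r$ on $X_g$. If $h$ is the centre, then an arm of $X_g$ contains two
positions that have incomparable outputs and are not adjacent in $\Gamma$. If $h$ is not the centre,
prescribe a jump to the centre of $X_g$, and no further jump until $v$ examines the block again. The
output of the centre is then at least as long as the two incomparable strings, so it is incomparable
with one of them. By the definition of closeness, we again have such an arm. In both cases, prescribe
that the dissolution selects this arm. The resulting simple block returns to $v$, and by
Lemma~\ref{lem:order}(e) it is passed to a graph that properly contains $\Gamma$. This can happen only
finitely often, which proves the claim.

Hence $v\Gamma$ is reset finitely often. After infinitely many of the passes to $\Gamma$, the round
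ends without a jump. The next block passed to $\Gamma$ then has no address below $v\Gamma$, so it
visits $v\Gamma$.
\end{proof}

Suppose that $\Phi_e$ never outputs anything. Its checker on the true path never makes an examination.
When it receives its permanent block, no other node below it holds a block. By
Lemma~\ref{lem:order}(c), no block that is live at this step is ever touched again. We call such steps
{\em quiet}. There are infinitely many, so the current values converge to a sequence $\bar x$. After a
quiet step, all existing variables have their limit values.

Let $D$ be the set of pairs $(\beta,x)$ such that $x$ differs from the current values at the start of
almost every round. For each $k$, a difference at the start of round $k$ has probability at most
$\delta$. By Fatou's lemma,
\begin{equation}\label{eq:loss}
P(D)\le\delta,\qquad\text{and}\qquad x=\bar x\ \text{ if }\ (\beta,x)\notin D.
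\end{equation}

If $\Phi_e(\beta,\bar x)$ is infinite, then the length of the output in rule~3 tends to infinity. By
Lemma~\ref{lem:path}, the true path then leaves the checker for $\Phi_e$ through a graph.

Let $u\Gamma$ be on the true path. When a simple block visits this mixer while it is empty, we can
prescribe that the coin selects a placement, that the block jumps to a given position $c$, and that it
returns without another jump. We call this {\em steering} the block to $c$. On the way back, $u$ passes
it to $\Gamma$ with current position $c$. The output of $c$ is then at least as long as all outputs in
earlier examinations by $u$.

\begin{lemma}\label{lem:congruence}
If $u\Gamma$ is on the true path, then non-adjacency in $\Gamma$ is a congruence.
\end{lemma}

\begin{proof}
Let $c'$ and $c''$ be adjacent, and steer a block to $c$. The output of $c$ is incomparable with the
output of $c'$ or of $c''$. So $c$ is adjacent to one of them, and non-adjacency is an equivalence
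relation.

Suppose that $a$ and $b$ are not adjacent, while $f(a)$ and $f(b)$ are, for some $f\in F$. Steer a
block to $a$ and prescribe that the mixer then holds it. The next visitor is joined with it. Prescribe
that both are marked, that the current position is $z=(b,f(b))$, and that there is no jump until $u$
examines the double block. Its set $G$ contains $f$ and the constant map with value $f(b)$. The centres
of these two crosses are $(a,f(a))$ and $(a,f(b))$. They had incomparable outputs when the second block
was passed. So the output of $z$ is incomparable with the output of one of them. But $z$ is
$\Gamma$-close to both centres, so there is an alarm. This happens infinitely often, a contradiction.
\end{proof}

\begin{lemma}\label{lem:distinct}
Let $\pi$ and $\rho$ be congruences. If $(\beta,\bar x/\pi)$ computes $\bar x/\rho$, then
$\pi\subseteq\rho$.
\end{lemma}

\begin{proof}
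Let $\Psi$ be the reduction, and suppose that $a$ and $b$ are equivalent for $\pi$ but not for $\rho$.
Let $\Phi_e(\beta,x)$ run $\Psi$ on $(\beta,x/\pi)$ and copy its output as long as this agrees with
$x/\rho$. The result is infinite for $x=\bar x$, so the true path leaves the checker $u$ for $\Phi_e$
through a graph.

Steer a block to $a$, and let $x_j$ be its leading variable. When $u$ passes it, $\Phi_e$ outputs at
least $j$ symbols. So the $j$th symbol output by $\Psi$ is the $\rho$-class of $a$. Now steer the same
block to $b$. While $u$ holds it, the variables read by this computation have current values that are
$\pi$-equivalent to the old ones. Hence $\Psi$ outputs the same symbol, which is now wrong, and
$\Phi_e$ outputs fewer than $j$ symbols. So $u$ holds the block forever, a contradiction.
\end{proof}

\head{The degrees in the interval}
Fix $e$ such that $\Phi_e(\beta,\bar x)$ is infinite. Let $u$ be its checker on the true path, let
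$u\Gamma$ be the next node, and let $\pi$ be the congruence from Lemma~\ref{lem:congruence}. We show
that $\Phi_e(\beta,\bar x)$ and $\bar x/\pi$ compute each other with the help of $\beta$.

We consider only steps after the last reset of $u\Gamma$. A {\em pass} now means a pass by $u$ to
$\Gamma$. {\em Equivalent} means $\pi$-equivalent in each coordinate. A live block is {\em inner} if it
is below $u\Gamma$ or has its address there. By Lemma~\ref{lem:order}(c), the other blocks that are
live at a pass are always the same, and they never move. Between passes only younger blocks are
created, so the inner blocks are consecutive in the order of age. By Lemma~\ref{lem:order}(b), an inner
block that jumps is passed again before it dies, is joined or is dissolved.

For a double block we use only one cross: the one selected by the first jump after its formation, or
any of them if there is no such jump. Then $\bar x$ determines a position of every block. Because $g$
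preserves $\pi$, closeness on the cross $X_g$ is the same as equivalence. There are no alarms at
$\Gamma$, so for both kinds of blocks we have:
\begin{equation}\label{eq:prefix}
\parbox{4.5in}{At a pass, the output of every position that is equivalent to the current position is a
prefix of the output of the current position.}
\end{equation}

\begin{lemma}\label{lem:predict}
Let $r$ be a position of a block that is being passed. Suppose that the current values, with this block
put at $r$, are equivalent to the corresponding terms of $\bar x$. Then the output $\sigma$ of $r$ is a
prefix of $\Phi_e(\beta,\bar x)$.
\end{lemma}

\begin{proof}
For an inner block $K$ and a position $r$, the {\em tuple} of $(K,r)$ assigns values to all variables
created before the next younger live block, or to all existing variables if there is none. It uses $r$
on $K$ and the current values elsewhere. We call $(K,r)$ a {\em witness} if its tuple is equivalent to
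an initial part of $\bar x$, and extends a tuple on which an output extending $\sigma$ has been
obtained at a pass. By assumption we start with a witness. We maintain one with the following property:
\begin{itemize}
\item[$(*)$] If $K$ has not jumped since its last pass and $r$ is equivalent to its current position,
then $r$ is the current position.
\end{itemize}
We are done as soon as the tuple of the witness is an initial part of $\bar x$.

Older blocks do not move while $K$ is live, and dead variables have their limit values. So a witness
remains a witness, except possibly in the following situations.
\begin{itemize}
\item $K$ is passed. The output of $r$ extends $\sigma$. If $r$ is equivalent to the current position,
we replace it by that position, using~\eqref{eq:prefix}. This gives $(*)$.

\item $K$ dies. Then $\bar x$ gives its current position, so $r$ is the current position by $(*)$. The
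next older inner block, at its current position, is a witness. If there is no such block, we are done.
This case includes an unmarked block in a join.

\item Blocks $A$ and $B$ form a double block with cross $X_g$ and parameter $a$. If the witness is
$(B,y)$, we continue with the position $(a,y)$. Suppose it is $(A,c)$. Let $(\bar c,\bar y)$ be the
position given by $\bar x$; then $\bar c$ is equivalent to $c$. If $c$ is equivalent to $a$, then $c=a$
by $(*)$, and we continue with $(a,\bar y)$. Otherwise $\bar c\ne a$, so $\bar y=g(\bar c)$, and we
continue with $(c,g(c))$.

\item A double block $K$ is reduced to an arm. Its current position was the centre, and $\bar x$ gives
a position on the selected arm. If $r$ is on the other arm, then the equivalence of these two positions
implies that $r$ is equivalent to the centre. So $r$ is the centre by $(*)$. In all cases $r$ is on the
selected arm, and we keep it.
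\end{itemize}
Now consider a later quiet step below $u\Gamma$. No inner block has jumped since its last pass, and the
current values agree with $\bar x$. By $(*)$, the tuple of the witness is an initial part of $\bar x$.
\end{proof}

\begin{lemma}\label{lem:decode}
At a pass, the output of the current position is a prefix of $\Phi_e(\beta,\bar x)$ if and only if the
current values are equivalent to the corresponding terms of $\bar x$. This holds at infinitely many
passes.
\end{lemma}

\begin{proof}
One direction is Lemma~\ref{lem:predict}. For the other, assume that the output is a prefix and that the
values are not equivalent. Let $K$ be the oldest block on which they are not equivalent. It is inner.
Let $h$ be its current position and $r$ the position given by $\bar x$.

Consider the last pass of $K$. Since then, neither $K$ nor any older block has moved. Hence the output
of $h$ at that pass is a prefix of $\Phi_e(\beta,\bar x)$. By Lemma~\ref{lem:predict}, so is the output
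of each position equivalent to $r$. It suffices to find such a position whose output is incomparable
with that of $h$.

If $K$ is simple, $r$ itself will do, because it is adjacent to $h$. Let $K$ be double, with $h=(c,y)$
and $r=(c',y')$. If $c$ and $c'$ are not equivalent, then $r$ will do again, since $c$ and $c'$ had
incomparable outputs when the first component was passed. Suppose they are equivalent. The positions
$h$ and $r$ are not equivalent, so they are not both on the graph of $g$. Hence $c$ and $c'$ are
equivalent to $a$, and $y$ and $y'$ are adjacent. By Lemma~\ref{lem:order}(e), $(a,y)$ and $(a,y')$
have incomparable outputs. By~\eqref{eq:prefix}, the output of $h$ extends that of $(a,y)$. So $(a,y')$
is the required position.

Finally, consider the last pass before a quiet step below $u\Gamma$. There is no jump between the two,
so at this pass the current values agree with $\bar x$.
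\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
With oracle $\beta$ we can follow the process. With $\bar x/\pi$ we can also recognize the passes
described in Lemma~\ref{lem:decode}, and their outputs give arbitrarily long prefixes of
$\Phi_e(\beta,\bar x)$. Conversely, with $\Phi_e(\beta,\bar x)$ we can recognize the same passes, and
their current values give arbitrarily long prefixes of $\bar x/\pi$. Hence every degree between $\beta$
and $(\beta,\bar x)$ is the degree of some $(\beta,\bar x/\pi)$. By Lemma~\ref{lem:distinct}, these
degrees are ordered by reverse inclusion of congruences. So the interval is isomorphic to $L$.
By~\eqref{eq:loss}, we have $x=\bar x$ with probability at least $1-\delta$.

It remains to transfer this to the uniform measure. By Lemma~\ref{lem:transfer} in the appendix, each
non-computable real $\alpha\in[0,1]$ corresponds to a pair $(\beta,x)$ of the same degree, and for
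uniform $\alpha$ this pair has distribution $P$. For each $\pi$, the distribution of $(\beta,x/\pi)$ is
computable and has no atoms. Let $\alpha_\pi$ be the image of $(\beta,x/\pi)$ under its distribution
function. The map $\alpha\mapsto\alpha_\pi$ is computable on the non-computable reals and preserves the
uniform measure. If $\alpha_\pi$ is not computable, it has the degree of $(\beta,x/\pi)$. So for almost
all $\alpha$, all these degrees belong to $R$. Since $\delta$ is arbitrary, the first item follows.

For the second item we inspect the exceptional sets. Each use of prescriptions excludes countably many
sets of the following form: there are infinitely many occasions (at the node with a given number), and
on all occasions after a given step some prescription is violated. Our prescriptions are computable, and
violations are seen after finitely many steps. So these sets are $\Pi^0_2$ and null. The set $D$ is
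$\Sigma^0_2$, uniformly in $\delta$. On the non-computable reals, the preimages of all these sets agree
with sets of the same complexity and the same measure.

A 2-random real avoids every null $\Pi^0_2$ set. It also avoids some member of every uniformly
$\Sigma^0_2$ sequence of sets of measure at most $2^{-k}$ (Kurtz, see~\cite[Chapters 6 and 7]{DH}).
So for a 2-random $\alpha$ there is a $\delta$ for which the whole argument applies and $x=\bar x$.
Each $\alpha_\pi$ is 2-random, because a test that covers it pulls back to a test that covers $\alpha$.
\end{proof}

\medskip
For the corollary we need the following result.

\begin{lemma}[Nies~\cite{Nies}]\label{lem:nies}
In the language of partial orders, the $\forall\exists\forall$-theory of finite distributive lattices
is hereditarily undecidable. That is, a set of $\forall\exists\forall$-sentences is undecidable if it
contains all logically valid ones and all its members hold in every finite distributive lattice.
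\end{lemma}

\begin{again}
If a set $R$ of degrees has measure one, then the $\forall\exists\forall$-theory of $(R,\le)$ is
undecidable.
\end{again}

\begin{proof}
For an $\forall\exists\forall$-sentence $\varphi$, let $\varphi^*$ state that $\varphi$ holds in every
interval $[\mathbf b,\mathbf a]$ with $\mathbf b\le\mathbf a$. This is again an
$\forall\exists\forall$-sentence. If $\varphi$ is logically valid, then $\varphi^*$ holds in $R$. If
$\varphi^*$ holds in $R$, then $\varphi$ holds in every finite distributive lattice, by
Theorem~\ref{th:main}. By Lemma~\ref{lem:nies}, the set of $\varphi$ for which $\varphi^*$ holds in $R$
is undecidable.
\end{proof}

Finite intervals give only a lower bound on the complexity of these theories. We do not know whether
the theory of the 2-random degrees interprets true arithmetic.

\section*{Appendix: Two standard facts about measures}

The first lemma justifies the use of prescriptions. Take for $E_t$ the event that step $t$ is an
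occasion and that its prescriptions are never violated.

\begin{lemma}[Folklore]\label{lem:levy}
Let $E_1,E_2,\dots$ be events determined by $\beta$, and let $c>0$. Almost surely, if for infinitely
many $t$ the conditional probability of $E_t$ given the first $t$ steps is at least $c$, then
infinitely many $E_t$ occur.
\end{lemma}

\begin{proof}
Fix $T$. By L\'evy's zero-one law, the conditional probability of $\bigcup_{i\ge T}E_i$ given the first
$t$ steps converges almost surely to the indicator of this event. If it is at least $c$ infinitely
often, the limit is $1$.
\end{proof}

The second lemma says that computable measures without atoms all induce the same distribution on
degrees. It goes back to Levin and Kautz, see~\cite{DH}. We regard a pair of sequences as one sequence
over the product alphabet.

\begin{lemma}\label{lem:transfer}
Let $Q$ be a computable measure without atoms on the sequences over a finite alphabet. Its distribution
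function $z\mapsto Q(\{z':z'\le_{\mathrm{lex}}z\})$ is computable and maps $Q$ to the uniform measure.
Each non-computable $\alpha\in[0,1]$ has exactly one preimage, which is computable from $\alpha$,
uniformly in $\alpha$ and $Q$.
\end{lemma}

\begin{proof}
The function maps the cylinders of each length onto adjacent closed intervals. Their endpoints are
computable, and their lengths are the measures of the cylinders. These lengths tend to zero along every
sequence, because $Q$ has no atoms. A non-computable $\alpha$ is not an endpoint. So it lies in exactly
one interval for each length, and we can find this interval from $\alpha$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AFR} N.~Ackerman, C.~Freer and D.~Roy. Noncomputable conditional distributions.
{\em Proceedings of LICS 2011}, 107--116.
\bibitem{BDL} G.~Barmpalias, A.~Day and A.~Lewis-Pye. The typical Turing degree.
{\em Proc. London Math. Soc.} 109 (2014). arXiv:1111.1064.
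\bibitem{Bauwens} B.~Bauwens. Conditional measure and the violation of Van Lambalgen's theorem for
Martin-L\"of randomness. arXiv preprint, 2015.
\bibitem{DH} R.~Downey and D.~Hirschfeldt. {\em Algorithmic Randomness and Complexity}. Springer, 2010.
\bibitem{GS} G.~Gr\"atzer and E.~T.~Schmidt. On congruence lattices of lattices.
{\em Acta Math. Acad. Sci. Hungar.} 13 (1962).
\bibitem{GM} N.~Greenberg and A.~Montalb\'an. Embedding and coding below a 1-generic degree.
{\em Notre Dame J. Formal Logic} 44 (2003).
\bibitem{HP} R.~H\"olzl and C.~Porter. Degrees of randomized computability. arXiv:1907.07815.
\bibitem{Kumabe} M.~Kumabe. Every $n$-generic degree is a minimal cover of an $n$-generic degree.
{\em J. Symbolic Logic} 58 (1993).
\bibitem{Lachlan} A.~Lachlan. Distributive initial segments of the degrees of unsolvability.
{\em Z. Math. Logik Grundlagen Math.} 14 (1968).
\bibitem{Lerman} M.~Lerman. {\em Degrees of Unsolvability}. Springer, 1983.
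\bibitem{Levin} L.~Levin. Randomness conservation inequalities; information and independence in
mathematical theories. {\em Information and Control} 61 (1984). Quoted from arXiv:2607.23830.
\bibitem{Nies} A.~Nies. Undecidable fragments of elementary theories.
{\em Algebra Universalis} 35 (1996).
\bibitem{Paris} J.~Paris. Measure and minimal degrees. {\em Ann. Math. Logic} 11 (1977).
\bibitem{Stillwell} J.~Stillwell. Decidability of the ``almost all'' theory of degrees.
{\em J. Symbolic Logic} 37 (1972).
\end{thebibliography}

\end{document}
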